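\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{stmaryrd}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\lb{\llbracket}
\def\rb{\rrbracket}
\def\ord{\mathrm{ord}}
\def\Li{\mathrm{Li}}
\def\pr{\mathrm{pr}}
\def\eps{\varepsilon}
\def\sM{\mathcal{M}}
\def\sK{\mathcal{K}}
\def\sS{\mathcal{S}}
\def\sL{\mathcal{L}}
\def\sO{\mathcal{O}}
\def\cartier{\mathscr{C}}
\def\fil{\mathscr{F}}
\def\v#1{{\bf #1}}

\title{On the exceptional primes of instanton numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
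\maketitle

\section{Introduction}
Our subject goes back to the count of rational curves on a quintic threefold by Candelas,
de la Ossa, Green and Parkes \cite{COGP91}. Their recipe applies to any operator
\[
L=\theta^n+a_{n-1}(t)\theta^{n-1}+\cdots+a_0(t)\in\Q(t)[\theta],\qquad \theta=t\frac{d}{dt},
\]
of order $n\ge3$ which is of MUM-type, that is, $a_i(0)=0$ for all $i$. Such an operator has a
standard basis of solutions $y_i\in\frac1{i!}\log^it+t\Q\lb t\rb[\log t]$, $0\le i<n$. One defines
the canonical coordinate $q=\exp(y_1/y_0)$ and rational numbers $A_r$ by
\[
\frac{y_2}{y_0}=\frac12\log^2q+V,\qquad V=\sum_{r\ge1}\frac{A_r}{r^2}\,\Li_2(q^r),
\]
where $\Li_d(x)=\sum_{k\ge1}x^k/k^d$. Equivalently, with $\theta_q=q\frac d{dq}$, the Yukawa coupling is
\[
K(q)=1+\theta_q^2V=1+\sum_{r\ge1}\frac{A_rq^r}{1-q^r}.
\]
For the Picard--Fuchs operators of mirror symmetry the \emph{instanton numbers} $A_r/r^2$ tend to be
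integers up to a common denominator. If $L$ has order $4$ and is self-dual, which means that
$y_0\theta y_3-y_3\theta y_0=y_1\theta y_2-y_2\theta y_1$, the same is observed for $A_r/r^3$.

Kontsevich, Schwarz and Vologodsky \cite{KSV06}, \cite{Vol07} explained this, outside a finite set of
primes, by the Frobenius action on $p$-adic cohomology. Beukers and Vlasenko \cite{BV} found an
elementary approach. They prove that the instanton numbers are $p$-integral whenever $L$ has an integral
and suitably normalized Frobenius structure \cite[Theorems 1.6, 1.7]{BV}. They construct one for the
simplicial family when $p>n+1$, and for the hyperoctahedral family when $p>n$, assuming that its operator
is irreducible \cite[Corollary 1.9]{BV}. A different route is open when a smooth mirror manifold is
at hand. One then combines a mirror theorem \cite{Giv98} with the theorem of Ionel and Parker
\cite{IP18} on Gopakumar--Vafa invariants. See \cite{BLP26} for the way back from there to Frobenius
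structures.

What happens at the primes which the $p$-adic method leaves out? The expectation is that they
contribute only a common denominator. This is Condition 5 in the definition of a Calabi--Yau equation in
\cite{AESZ10}; compare also the introduction of \cite{Vol07}. We give two answers. For complete
intersections in toric varieties, in any dimension, with any number of parameters and with or without a
smooth mirror, there are no exceptional primes (Theorem \ref{toric}). For Picard--Fuchs operators in
general the expectation is false, already for self-dual operators of order $4$ (Theorem \ref{nodal}).
\smallskip

{\bf Toric complete intersections.}
\smallskip

Let $\Delta\subset\R^n$, $n\ge2$, be a reflexive polytope with non-zero lattice points
$\v v_1,\ldots,\v v_N$, and let $\deg(\v u)$ be the least $d\ge0$ with $\v u\in d\Delta$. A
\emph{nef-partition} \cite{BB96} is a decomposition $\deg=d_1+\cdots+d_c$ into non-zero, non-negative, convex and
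positively homogeneous functions which are integral on $\Z^n$. The case $c=1$ is that of hypersurfaces.
Each $d_\nu$ is linear on the cone over any proper face of $\Delta$, and each index $i$ lies in exactly one
\emph{block} $B_\nu=\{i: d_\nu(\v v_i)=1\}$. We put
\[
\Lambda=\Big\{k\in\Z^N:\sum_ik_i\v v_i=0\Big\},\qquad |k|_\nu=\sum_{i\in B_\nu}k_i .
\]
A large complex structure limit is specified by a projective simplicial fan $\Sigma$ with rays
$\v v_1,\ldots,\v v_N$ which refines the fan over the faces of $\Delta$. Such fans always exist. We do not
ask that $\Sigma$ be smooth.

\begin{definition}
Let $\tau=\{i,j\}$ be such that $\v v_i,\v v_j$ span a two-dimensional cone of $\Sigma$. Let
$\eps_i,\eps_j$ be variables and $\eps_l=0$ for $l\notin\tau$. With $(x)_m=\Gamma(x+m)/\Gamma(x)$ put
\[
\Phi_\tau(z,\eps)=\sum_{\substack{k\in\Lambda\\ k_l\ge0\text{ for }l\notin\tau}}
\frac{\prod_\nu(1+|\eps|_\nu)_{|k|_\nu}}{\prod_l(1+\eps_l)_{k_l}}\;z^{k+\eps}.
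\]
The period $F$, the canonical coordinates $q_i$ and the series $V_{ij}$ are defined by
\[
\log\Phi_\tau=\log F+\eps_i\log q_i+\eps_j\log q_j+V_{ii}\eps_i^2+V_{ij}\eps_i\eps_j+V_{jj}\eps_j^2+\cdots.
\]
\end{definition}

These are the usual hypergeometric series of toric mirror symmetry \cite{HLY96}, \cite{Giv98}, except that no
linear relations are imposed on the $\eps_l$. The series $F$, $q_i$, $V_{ii}$ do not depend on the
choice of $\tau$.

\begin{theorem}[integrality at all primes]\label{toric}
For every reflexive polytope, every nef-partition and every $\Sigma$ as above, the series $q_i/z_i$ have
integer coefficients and
\[
V_{ij}=\sum_{\beta\in\Lambda\setminus\{0\}}n^{ij}_\beta\,\Li_2(q^\beta)
\qquad\text{with}\quad n_\beta^{ij}\in\Z.
\]
The case $i=j$ is included.
\end{theorem}

To see the geometric meaning, let $D_1,\ldots,D_N$ be the invariant divisors of the toric variety of
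$\Sigma$, and $M$ the Calabi--Yau complete intersection given by the nef-partition. Let $\gamma$ be a
product of $\dim M-2$ ambient Cartier divisors. The genus $0$ instanton numbers of $M$ with insertion $\gamma$, in
the normalization of \cite{KP08}, are
\[
n_\beta(\gamma)=\sum_{i\le j}(D_i\cdot D_j\cdot M\cdot\gamma)\,n_\beta^{ij}.
\]
The two-dimensional cones of $\Sigma$ are smooth, so these intersection numbers are integers, and we get
$n_\beta(\gamma)\in\Z$. For smooth $M$ this consequence is known from the mirror theorem and
\cite{IP18}. From dimension $4$ onwards $M$ is in general singular, and \cite{IP18} does not apply. The
integrality of the individual $n^{ij}_\beta$ appears to be new in every dimension. The assertion about $q_i$
is a first step of the proof. For that question see \cite{KR08}, \cite{De11}, \cite{GHHPS}, \cite{BS24}.

For the two families of \cite{BV} all restrictions disappear. We use the natural parameters, in which
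\[
y_0=\sum_{k\ge0}\frac{((n+1)k)!}{k!^{n+1}}\,t^k\quad\text{(simplicial)},\qquad
y_0=\sum_{k\ge0}\ \sum_{k_1+\cdots+k_n=k}\frac{(2k)!}{(k_1!\cdots k_n!)^2}\,t^k\quad\text{(hyperoctahedral)}.
\]
They are $t^{n+1}$ and $t^2$ in the notation of \cite{BV}.

\begin{corollary}\label{families}
In the simplicial and hyperoctahedral families $A_r/r^2\in\Z$ for all $n\ge3$ and $r\ge1$.
The hyperoctahedral operator is irreducible for all $n\ge2$, as conjectured in \cite[Remark 1.10]{BV}.
\end{corollary}

{\bf Nodal family.}
\smallskip

Consider the pencil of threefolds
\begin{equation}\label{pencil}
x_1+x_2+x_3+\frac{x_4^3}{x_1x_2x_3}+\frac t{x_4}+(t-3)x_4=1+2t.
\end{equation}
It is the conifold locus, in the parametrization of Horn and Kapranov \cite{Kap91}, of the two-parameter family mirror to
hypersurfaces of degree $7$ in $\mathbb P(1,1,1,1,3)$. It has the period
\[
y_0=\sum_{k,b\ge0}\frac{(2k+7b)!}{k!\,(k+3b)!\,b!^4}\;\frac{t^{k+3b}(t-3)^k}{(1+2t)^{2k+7b}}
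=1-6t+80t^2-248t^3+\cdots.
\]

\begin{theorem}[an exceptional prime]\label{nodal}
The Picard--Fuchs operator $L$ of \eqref{pencil}, with holomorphic solution $y_0$, has the following properties.
\begin{itemize}
\item[(i)] It has order $4$ and is irreducible, self-dual and of MUM-type. Both $y_0$ and $q^3$ lie in $\Z\lb t\rb$.
\item[(ii)] There is an integer $D\ge1$ such that $D\,A_r/r^3\in\Z[\frac13]$ for all $r$.
\item[(iii)] The powers of $3$ in the denominators grow exponentially:
\[
\limsup_{r\to\infty}\frac{-\ord_3(A_r)}{r}=\frac32 .
\]
\item[(iv)] The numbers $A_r/r^2$ still have unbounded denominators if $K(q)$ is replaced by $K(\lambda q)$, for any
$\lambda\in\Q^\times$.
\end{itemize}
\end{theorem}

The first five values of $A_r/r^3$ are
\[
-\frac43,\qquad-\frac{50}{9},\qquad\frac{17461}{81},\qquad-\frac{202966}{243},\qquad-\frac{5346022}{729}.
\]
Denominators can always be produced by a bad scaling of $t$. Part (iv) says that this is not what
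happens here. The geometric reason for the prime $3$ is that the node of \eqref{pencil} degenerates at
$t=3/8$, a point which is $3$-adically close to the MUM point.

\begin{remark}
We point out what is not proved. A small resolution of the nodal Calabi--Yau model of \eqref{pencil} is a
smooth Calabi--Yau threefold with $h^{2,1}=1$. In the language of \cite{DS18}, $L$ has a strong
B-incarnation. But this threefold is not projective, and we do not decide whether an exceptional prime can
occur for smooth projective Calabi--Yau threefolds. Secondly, Theorem \ref{toric} concerns division by
$r^2$. When $\dim M=3$ the variety $M$ is smooth and the third power of $r$ comes from \cite{IP18}. We do
not reprove this.
\end{remark}

The Cartier operator, admissible rational functions and the excellent Frobenius lift are taken from
\cite{DCIII} and \cite{BV}. The idea of reading off Frobenius from $p$-adic limits of expansion coefficients is
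from \cite{BVzeta}. We differ from these papers in never constructing a full Frobenius structure. We follow
the periods only to second order in $\eps$. This removes the need for symmetry, cyclicity and the $n$-th
Hasse--Witt condition, and leaves $p=2$ as the only prime which needs extra care. Theorem \ref{toric} is proved in
Sections \ref{sec:cartier} and \ref{sec:proof}, Corollary \ref{families} in Section \ref{sec:families}, and
Theorem \ref{nodal} in Sections \ref{sec:nodal}--\ref{sec:three}.

\section{Cartier operator and periods}\label{sec:cartier}
We keep $\Delta$ and the nef-partition. For use in Section \ref{sec:good} we allow a more general fan. Let
$I\subset\{1,\ldots,N\}$ and let $\Sigma$ be a projective simplicial fan with rays $\v v_i$, $i\in I$. We assume that the
generators of each two-dimensional cone lie in a common proper face of $\Delta$ and that this cone contains no other
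$\v v_l$. Fix a strictly convex support function $w$ of $\Sigma$ which is integral on $\Z^n$ and positive outside
$\v 0$. Put $w_l=w(\v v_l)$.

Let $p$ be any prime and $R_0$ a $p$-adically complete domain of characteristic $0$ with a Frobenius lift $\sigma$. Put
$R=R_0\lb s\rb$ and $R_\Q=R_0[1/p]\lb s\rb$, with $s^\sigma=s^p$. Choose elements $z_l\in s^{w_l}R$, $l=1,\ldots,N$,
such that
\[
z_i\in a_is^{w_i}(1+sR),\qquad a_i\in R_0^\times,\qquad a_i^\sigma=a_i^p\qquad(i\in I).
\]
A Laurent series $\sum c_{\v u}\v x^{\v u}$ is \emph{admissible} if $c_{\v u}\in s^{w(\v u)}R$ for all $\v u\in\Z^n$.
Admissible series form a ring $\sS$, in which the polynomials
\[
f_\nu=1-\sum_{l\in B_\nu}z_l\v x^{\v v_l},\qquad \nu=1,\ldots,c,
\]
are units. We use multi-index notation for $m\in\Z_{\ge0}^c$, so that $f^{m+1}=\prod f_\nu^{m_\nu+1}$ and
$|m|=\sum m_\nu$. Put
\[
\eta_{m,\v u}=m!\,\frac{s^{w(\v u)}\v x^{\v u}}{f^{m+1}},\qquad\text{where }d_\nu(\v u)\le m_\nu\text{ for all }\nu .
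\]
Let $\sM\subset\sS$ be the module of all sums $\sum c_{m,\v u}\eta_{m,\v u}$ with $c_{m,\v u}\in R$. Infinite sums are
allowed; they converge because $m!\to0$. Let $\sM(1)$ be the span of the $\eta_{m,\v u}$ with $|m|\le1$. It is generated by
\[
\omega=\frac1{f_1\cdots f_c}\qquad\text{and}\qquad\eta_l=\frac{s^{w_l}\v x^{\v v_l}}{f_\nu}\,\omega\quad(l\in B_\nu,\ \nu=1,\ldots,c).
\]
Replacing $z_l$ by $z_l^\sigma$ and $w$ by $pw$ gives $R$-modules $\sS^\sigma$, $\sM^\sigma$, $\sM^\sigma(1)$. The Cartier
operator is
\[
\cartier:\sS\to\sS^\sigma,\qquad\sum c_{\v u}\v x^{\v u}\mapsto\sum c_{p\v u}\v x^{\v u}.
\]

Define admissible polynomials $G_\nu$ by $f_\nu^p=f_\nu^\sigma(\v x^p)-pG_\nu$. We put $\omega_*=\omega$ if $p$ is odd, and
\[
\omega_*=\prod_\nu\frac{f_\nu}{f_\nu^2-4G_\nu}=\sum_{h\in\Z_{\ge0}^c}\frac{4^{|h|}G^h}{f^{2h+1}}\qquad\text{if }p=2.
\]
Let $b(k)=\ord_2(2^{|k|}/k!)$. This is the total number of ones in the binary expansions of the entries of $k$. The term of
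index $h$ in $\omega_*$ lies in $2^{b(h)}\sM$. So $\omega_*\in\omega+p\sM$ for every $p$.

\begin{lemma}\label{cartier}
We have $\cartier(\sM)\subset\sK:=R\,\omega_*^\sigma+p\,\sM^\sigma(1)+p^2\sM^\sigma$.
\end{lemma}

\begin{proof}
Write $\eta_{m,\v u}=m!A/f^{m+1}$ and put $m'_\nu=\lfloor m_\nu/p\rfloor$. Bring this fraction to the denominator
$(f^p)^{m'+1}$ and expand in powers of the $pG_\nu$. We get
\begin{equation}\label{expansion}
\cartier\Big(m!\frac{A}{f^{m+1}}\Big)=\sum_{k\in\Z_{\ge0}^c}\frac{m!}{m'!}\,\frac{p^{|k|}}{k!}\cdot(m'+k)!\,
\frac{Q_k}{(f^\sigma)^{m'+k+1}},\qquad Q_k=\cartier\big(Af^{p(m'+1)-m-1}G^k\big).
\end{equation}
On the support of $Q_k$ we have $d_\nu<m'_\nu+k_\nu+1$, hence $d_\nu\le m'_\nu+k_\nu$. Since $\ord_p(m!/m'!)=|m'|$, the term
of index $k$ lies in $p^e\sM^\sigma$ with $e=|m'|+\ord_p(p^{|k|}/k!)$.

For odd $p$ we have $e\ge\min(2,|m'+k|)$, which is what we need. For $p=2$ this inequality fails only if $m'=0$ and $k=2h$
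with $b(h)=1$. Then $m!=1$ and $Q_0\in R$. From $G_\nu^2\equiv G_\nu^\sigma(\v x^2)$ we get $Q_{2h}\equiv Q_0(G^\sigma)^h$ modulo $2$.
So these terms and the term $k=0$ add up to $Q_0\omega_*^\sigma$ modulo $4\sM^\sigma$.

Each value of $m'+k$ arises from only finitely many $m$, so the result extends to infinite sums.
\end{proof}

Now let $\tau=\{i,j\}$ correspond to a two-dimensional cone of $\Sigma$. For integers $\eps_i,\eps_j\ge0$ and $\eta\in\sM$ define
\[
P(\eta;\eps)=\frac{\text{coefficient of }\v x^{\eps_i\v v_i+\eps_j\v v_j}\text{ in }\eta}{z^\eps B(\eps)}\in R_\Q,
\qquad B(\eps)=\frac{\prod_\nu|\eps|_\nu!}{\eps_i!\,\eps_j!}.
\]
We write $P^\sigma$ for the same construction on $\sM^\sigma$. Thus $P^\sigma(\eta^\sigma;\eps)=P(\eta;\eps)^\sigma$.

\begin{lemma}\label{periods}
For $\eps$ $p$-adically close to $0$, the coefficient of any given power of $s$ in $P(\eta;\eps)$ is given by a convergent power series in $\eps$.
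The resulting $R$-linear map $P:\sM\to R_\Q\lb\eps_i,\eps_j\rb$ commutes, coefficient by coefficient, with the infinite sums which define $\sM$.
Moreover:
\begin{itemize}
\item[(a)] $P(\omega;\eps)=z^{-\eps}\Phi_\tau(z,\eps)$.
\item[(b)] $P(\eta;0)\in R$ and $P(\eta;\eps)|_{s=0}\in R_0\lb\eps_i,\eps_j\rb$. At $s=0$ we have $P(\omega;\eps)=1$, and
$P(\eta_l;\eps)$ equals $\eps_l/a_l$ for $l\in\tau$ and $0$ otherwise.
\item[(c)] $P(\eta;p\eps)\equiv(z^\sigma/z^p)^\eps\,P^\sigma(\cartier\eta;\eps)$ modulo terms of degree $\ge3$ in $\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
The multinomial theorem gives
\begin{equation}\label{period-formula}
P(\eta_{m,\v u};\eps)=\sum_k\frac{\prod_\nu(1+|\eps|_\nu)_{m_\nu+|k|_\nu}}{\prod_l(1+\eps_l)_{k_l}}\;s^{w(\v u)}z^k,
\end{equation}
summed over $k\in\Z^N$ with $\v u+\sum k_l\v v_l=0$ and $k_l\ge0$ for $l\notin\tau$. This contains (a). Choose a linear function
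$\ell\le d_\nu$ which agrees with $d_\nu$ at $\v v_i$ and $\v v_j$. Then
$0=\ell(\v u)+\sum k_l\ell(\v v_l)\le m_\nu+|k|_\nu$. So the numerators in \eqref{period-formula} are polynomials.

Subtract from $w$ a linear function so that the difference $w'$ is $\ge0$ and vanishes exactly on the cone of $\tau$. The term of
index $k$ has $s$-adic order at least $w'(\v u)+\sum_{l\notin\tau}k_lw'(\v v_l)$. Suppose this is at most $e$. Then the $k_l$ with
$l\notin\tau$ are bounded and $\v u$ is at bounded distance from the cone, so $k_i,k_j$ are bounded from above. Hence $k_l\le C$ for all
$l$, with $C$ depending on $e$ but not on $m,\v u$. The coefficient of $s^e$ in \eqref{period-formula} is therefore of the form
\[
\frac{H(\eps)}{C!^N(1+\eps_i)_C(1+\eps_j)_C},\qquad H\in R_0[\eps_i,\eps_j].
\]
Each term of $H$ is divisible by the symbols $(1+|\eps|_\nu)_{m_\nu+|k|_\nu}$ and, for $l\in\tau$ with $k_l<0$, by
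$\eps_l(\eps_l-1)\cdots(\eps_l+k_l+1)$. These are at most $c+2$ runs of consecutive linear factors, of total length at least $|m|$. At least
$|m|/p-c-2$ of the factors lie in the ideal $(p,\eps_i,\eps_j)$. So $H\to0$ in the topology of this ideal as $|m|\to\infty$. This proves
the convergence statements. The power series depends only on $\eta$, because its values on a dense set do.

At $s=0$ only terms with $k_l=0$ for $l\notin\tau$ and $k_i,k_j\le0$ survive, and these are polynomials in $\eps$ over $R_0$.
Also $P(\eta;0)$ is the constant term of $\eta$. This gives (b).

For (c), the definition of $\cartier$ gives
\[
\frac{B(p\eps)}{B(\eps)}P(\eta;p\eps)=(z^\sigma/z^p)^\eps P^\sigma(\cartier\eta;\eps).
\]
Take $\eps=p^h\eps'$ with $\eps'$ fixed and $h\to\infty$. It suffices to show that $B(p\eps)/B(\eps)=1+o(p^{2h})$, for then the homogeneous
parts of degree $\le2$ in (c) agree at every $\eps'$. This is a weak form of Jacobsthal's congruence. The quotient is $1$ if $i,j$ lie in
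different blocks. Otherwise it is the product of $1+p\eps_i/a$ over $0<a<p\eps_j$ with $p\nmid a$. The factors for $a$ and $p\eps_j-a$ multiply to
\[
1+\frac{p^2\eps_i(\eps_i+\eps_j)}{a(p\eps_j-a)},
\]
and $\sum_aa^{-2}\to0$ as $h\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{toric}}\label{sec:proof}
We begin with the standard criterion, compare \cite{KSV06} and \cite[Lemma 2.2]{BV}.

\begin{lemma}\label{moebius}
Let $G=\sum N_\beta q^\beta=\sum n_\beta\Li_d(q^\beta)$. If $G(q)-p^{-d}G(q^p)$ has coefficients in $p^{-e}\Z_p$, then
$n_\beta\in p^{-e}\Z_p$ for all $\beta$.
\end{lemma}

\begin{proof}
M\"obius inversion gives $n_\beta=\sum_{k\mid\beta,\,p\nmid k}\mu(k)k^{-d}(N_{\beta/k}-p^{-d}N_{\beta/pk})$, where $N$ vanishes at non-integral indices.
\end{proof}

We stay in the setting of Section \ref{sec:cartier}. Define $R$-linear maps $\pi_0,\pi_i,\pi_{ij}:\sM\to R_\Q$ by
\[
\Pi(\eta;\eps):=(z/q)^\eps P(\eta;\eps)=\pi_0(\eta)+\sum_i\pi_i(\eta)\eps_i+\sum_{i\le j}\pi_{ij}(\eta)\eps_i\eps_j+\cdots.
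\]
Then $\pi_0(\omega)=F\in1+sR$, $\pi_i(\omega)=0$ and $\pi_{ij}(\omega)=FV_{ij}$. Lemma \ref{periods}(c) becomes
\begin{equation}\label{frobenius}
\Pi(\eta;p\eps)\equiv(q^\sigma/q^p)^\eps\,\Pi^\sigma(\cartier\eta;\eps).
\end{equation}

\begin{lemma}\label{first-order}
For $i\in I$ we have $\pi_i(\sM)\subset R$ and $q_i/z_i\in1+sR$.
\end{lemma}

\begin{proof}
Put $\mu_i=\frac1p\log(q_i^\sigma/q_i^p)$. The linear terms of \eqref{frobenius} give
\[
\pi_i(\eta)=\mu_i\pi_0(\eta)+\tfrac1p\pi_i^\sigma(\cartier\eta).
\]
Since $\cartier\eta\in R\omega^\sigma+p\sM^\sigma$, the last term lies in $\pi_i^\sigma(\sM^\sigma)$. Suppose that
$\pi_i(\sM)\subset R+s^eR_\Q$. This holds for $e=1$ by Lemma \ref{periods}(b). Then $\pi_i^\sigma(\sM^\sigma)\subset R+s^{pe}R_\Q$.
Taking $\eta=\omega$ shows that $\mu_i\in R+s^{pe}R_\Q$, and the same follows for every $\pi_i(\eta)$. By induction
$\pi_i(\sM)\subset R$ and $\mu_i\in R$.

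As $z_i^\sigma/z_i^p\in1+pR$, the series $\lambda=\log(q_i/z_i)\in sR_\Q$ satisfies $\lambda-\lambda^\sigma/p\in R$. The
Dieudonn\'e--Dwork lemma gives $\exp\lambda\in1+sR$.
\end{proof}

For the indices outside $I$ we need a substitute for the missing $\pi_l$. A \emph{complementary period} is a pair of $R$-linear maps
$\rho$ on $\sM$ and $\rho^\sigma$ on $\sM^\sigma$, with values in $R^{N-\#I}$, which commute with infinite sums and satisfy the following conditions:
\begin{itemize}
\item $\rho^\sigma(\eta^\sigma)=\rho(\eta)^\sigma$ for all $\eta$;
\item $\rho(\omega)=0$, and the $\rho(\eta_l)$ with $l\notin I$ form a basis;
\item $\rho(\eta)=0$ implies $\rho^\sigma(\cartier\eta)=0$.
\end{itemize}
When $\#I=N$ the zero map will do.

\begin{proposition}\label{second-order}
Suppose that $q_i^\sigma=q_i^p$ for all $i\in I$ and that a complementary period exists. Then
$2(V_{ij}-p^{-2}V_{ij}^\sigma)\in R$. If $\#I=N$, then $V_{ij}-p^{-2}V_{ij}^\sigma\in R$, also for $p=2$.
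\end{proposition}

\begin{proof}
Now \eqref{frobenius} reads
\begin{equation}\label{eigen}
\pi_0^\sigma\circ\cartier=\pi_0,\qquad\pi_i^\sigma\circ\cartier=p\,\pi_i,\qquad\pi_{ij}^\sigma\circ\cartier=p^2\pi_{ij}.
\end{equation}
Let $\fil$ be the kernel of the map $(\pi_0,(\pi_i)_{i\in I},\rho):\sM\to R^{N+1}$. By Lemma \ref{periods}(b) its matrix on
$\omega,\eta_1,\ldots,\eta_N$ is block triangular and invertible modulo $s$. Hence these elements are a basis of $\sM(1)$, and
$\sM=\sM(1)\oplus\fil$. In the same way $\sM^\sigma=\sM^\sigma(1)\oplus\fil^\sigma$, and $\cartier(\fil)\subset\fil^\sigma$. We denote
both projections to the second summand by $\pr$. We claim that
\begin{equation}\label{key}
\sK\cap\fil^\sigma=p^2\fil^\sigma.
\end{equation}
Indeed, $\pi_0^\sigma(\omega_*^\sigma)$ is a unit, so in an element of $\sK\cap\fil^\sigma$ the coefficient of $\omega_*^\sigma$ is divisible by
$p$. The element then lies in $\sM^\sigma(1)+p^2\sM^\sigma$, and we apply $\pr$.

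By Lemma \ref{cartier} and \eqref{key} we have $\cartier(\fil)\subset p^2\fil^\sigma$. So \eqref{eigen} gives
$\pi_{ij}(\pr\,\sM)\subset\pi_{ij}^\sigma(\pr\,\sM^\sigma)$. The left side lies in $R+sR_\Q$ by Lemma \ref{periods}(b). If it lies in
$R+s^eR_\Q$, then the right side lies in $R+s^{pe}R_\Q$. Therefore $\pi_{ij}(\fil)$ and $\pi_{ij}^\sigma(\fil^\sigma)$ are contained in $R$.

Next, \eqref{eigen} and $\rho^\sigma(\cartier\omega)=0$ show that $\pr(\cartier\omega)=\cartier\omega-(F/F^\sigma)\omega^\sigma$. This element lies in
$\pr(\sK)=R\,(\pr\,\omega_*)^\sigma+p^2\fil^\sigma$. Applying $\pi_{ij}^\sigma$ we find
\begin{equation}\label{almost}
F\,(p^2V_{ij}-V_{ij}^\sigma)\in R\,\pi_{ij}(\pr\,\omega_*)^\sigma+p^2R.
\end{equation}
For odd $p$ we have $\pr\,\omega_*=0$ and we are done. For $p=2$ put $\xi=(\omega_*-\omega)/2\in\sM$. Then $\pr\,\omega_*=2\,\pr\,\xi$, which gives
the first assertion.

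It remains to show that $\pi_{ij}(\pr\,\xi)\in2R$ when $p=2$ and $\#I=N$. Put
\[
Q_k=\cartier(f_1\cdots f_c\,G^k),\qquad T_k=\frac{2^{|k|}Q_k}{(f^\sigma)^{k+1}}\in2^{b(k)}\sM^\sigma,\qquad
\zeta=\frac12\sum_{|k|=1}T_k\in\sM^\sigma(1).
\]
Then $\cartier\omega=\sum T_k$. Since $f_\nu^2-4G_\nu=f_\nu^\sigma(\v x^2)-6G_\nu$, we also have $\cartier\omega_*=\sum3^{|k|}T_k$. Hence
\begin{equation}\label{xi}
\cartier\xi=\sum_k\frac{3^{|k|}-1}2\,T_k .
\end{equation}
The coefficient of $T_k$ is odd if $|k|$ is odd, and divisible by $4$ otherwise. Together with the proof of Lemma \ref{cartier} this gives
\[
\cartier\xi\equiv2\zeta,\qquad\cartier\omega\equiv Q_0\omega^\sigma+2Q_0\xi^\sigma+2\zeta\pmod{4\sM^\sigma}.
\]
Apply $\pi_l^\sigma$ for any $l$ and use \eqref{eigen}. We get
\begin{equation}\label{mod2}
\pi_l(\xi)\equiv\pi_l^\sigma(\zeta)\equiv Q_0\,\pi_l(\xi)^\sigma\pmod2.
\end{equation}

We compute $\pi_l(\xi)$ at $s=0$. By strict convexity of $w$, the map
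$\sum c_{\v u}\v x^{\v u}\mapsto\sum_{k\ge0}(c_{k\v v_l}/z_l^k)|_{s=0}\,X^k$ is a ring homomorphism on $\sS$. It sends $(f_\nu,G_\nu)$ to
$(1-X,X-X^2)$ if $l\in B_\nu$, and to $(1,0)$ otherwise. So it sends $\omega_*$ to $1/(1-5X)$, and
$\pi_l(\xi)|_{s=0}=\frac12\log5\in2\Z_2$. Iteration of \eqref{mod2} now shows that $\pi_l(\xi)$ and $\pi_l^\sigma(\zeta)$ lie in $2R$ for all $l$.

It follows that $\zeta\in R\omega^\sigma+2\sM^\sigma(1)$. In terms of the unit vectors $e_\nu\in\Z^c$ this says that
$Q_{e_\nu}\equiv\gamma_\nu f_\nu^\sigma\pmod2$ with $\gamma_\nu\in R$. Modulo $8\sM^\sigma$ only the indices $k=e_\nu+2h$ with $b(h)\le1$ contribute to
\eqref{xi}. For these $Q_k\equiv\gamma_\nu f_\nu^\sigma(G^\sigma)^h\pmod 2$. Summing over $\nu$ and $h$ we obtain
\[
\cartier\xi\in2(\gamma_1+\cdots+\gamma_c)\,\omega_*^\sigma+4\sM^\sigma(1)+8\sM^\sigma\subset2\sK .
\]
In particular $\pi_0(\xi)\in2R$, so that $\xi-\pr\,\xi\in2\sM(1)$. Then $\cartier(\pr\,\xi)\in2\sK\cap\fil^\sigma=8\fil^\sigma$ by \eqref{key}, and
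\eqref{eigen} gives $\pi_{ij}(\pr\,\xi)\in2R$. By \eqref{almost} this finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toric}]
Here $\#I=N$. Let $R_0$ be the $p$-adic completion of $\Z[a_1^{\pm1},\ldots,a_N^{\pm1}]$ with $a_i^\sigma=a_i^p$. Lemma \ref{first-order} with
$z_i=a_is^{w_i}$ shows that $q_i/z_i$ has $p$-integral coefficients. Hence $a_i\mapsto a_iq_i/z_i$, $s\mapsto s$ is an automorphism of $R$. Its inverse provides
new elements $z_i\in a_is^{w_i}(1+sR)$ for which $q_i=a_is^{w_i}$. For these Proposition \ref{second-order} applies, and Lemma \ref{moebius} gives
$n_\beta^{ij}\in\Z_p$. This holds for every $p$.
\end{proof}

\section{Simplicial and hyperoctahedral families}\label{sec:families}

\begin{proof}[Proof of Corollary \ref{families}]
In the simplicial case $N=n+1$ and $\Lambda=\Z\cdot(1,\ldots,1)$. The $\Phi_\tau$ are restrictions of the single series
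\[
\sum_{k\ge0}\frac{(1+\eps_1+\cdots+\eps_N)_{Nk}}{\prod_l(1+\eps_l)_k}\prod_lz_l^{k+\eps_l}.
\]
For $\eps_1=\cdots=\eps_N=\eps$ and $t=z_1\cdots z_N$ it becomes $y_0+\eps y_1+\eps^2y_2+\cdots$, by the method of Frobenius. So $q=q_1\cdots q_N$ and
$V=\sum_{i\le j}V_{ij}$, and Theorem \ref{toric} applies.

In the hyperoctahedral case we first use the parameter $t$ of \cite{BV}. By \cite[Proposition 6.1]{BV} the period $y_0$ is annihilated by an operator $L$ of order $n$ and
of MUM-type. We find its solutions by the familiar Laplace transform of products of Bessel functions. Write
\[
g(\eps)=\sum_{k\ge0}\frac{t^{2k+2\eps}}{(1+\eps)_k^2}=g_0+2\eps g_1+\cdots,
\]
so that $g_0,g_1$ are solutions of $\theta^2-4t^2$. Define $\sL$ on $\C\lb t\rb[\log t]$ by expanding the rule
$\sL(t^{m+\eps})=(1+\eps)_mt^{m+\eps}$ in powers of $\eps$. It is injective, it commutes with $\theta$ and with
$\partial=\partial/\partial\log t$, and $\theta t\sL=\sL t$. Also $y_0=\sL(g_0^n)$.

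Let $E=\sum_{j=0}^Jt^jE_j(\theta)$ be any operator with $E(y_0)=0$. The commutation rules give
\[
\theta(\theta-1)\cdots(\theta-J+1)\,E\,\sL=\sL\,\tilde E
\]
for some $\tilde E\in\C[t][\theta]$, and $\tilde E(g_0^n)=0$. The Bessel operator has differential Galois group $SL_2$ \cite{Ko68}, which acts irreducibly on the span of
the $g_0^{n-i}g_1^i$. So $\tilde E$ annihilates all of them, and $E\sL(g_0^{n-i}g_1^i)$ is a polynomial in $t$ for $0\le i\le n$. Applying $\partial$, we see that $E$ annihilates the $n$ functions
\[
y_i=\frac1{i!}\sL(g_0^{n-i}g_1^i),\qquad0\le i<n.
\]
In particular they form the standard basis of $L$. The solution space of a right factor of $L$ of positive order is stable under $\partial$. It therefore contains $y_0$, hence
all $y_i$. So $L$ is irreducible.

Now let $n\ge3$, and let $q$ and $V$ refer to the parameter $t^2$. The coefficient of $\eps\eps'$ in
$\log\sL(g(\eps)g(\eps')g_0^{n-2})$ is then $2V$. This series is the hypergeometric series of the cross-polytope at $z_l=t$, with $\eps$ attached to the two
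vertices on the first axis and $\eps'$ to the two on the second axis. Let $\v v_1,\v v_2$ be the first two unit vectors. By symmetry $2V=4V_{12}$ and $q=q_l^2$ for all $l$. Every $q^\beta$ which occurs is a positive power of $q$,
and each power comes from finitely many $\beta$. So Theorem \ref{toric} gives $A_r/r^2\in\Z$.
\end{proof}

\section{Nodal family}\label{sec:nodal}
From now on $n=4$ and $c=1$. The vertices of $\Delta$ are the unit vectors $\v v_1,\v v_2,\v v_3$ and
\[
\v v_4=(-1,-1,-1,3),\qquad\v v_5=(0,0,0,-1),\qquad\v v_6=(0,0,0,1).
\]
A facet is spanned by three of $\v v_1,\ldots,\v v_4$ and one of $\v v_5,\v v_6$, and its vertices are a basis of $\Z^4$. So $\Delta$ is reflexive and $N=6$. Up to scaling of $\v x$ the
polynomial $f=1-\sum z_l\v x^{\v v_l}$ depends only on $X=z_5z_6$ and $Y=z_1z_2z_3z_4z_5^3$. The pencil \eqref{pencil} is given by
\begin{equation}\label{horn}
z=\frac{(1,1,1,1,t,t-3)}{1+2t},\qquad X=\frac{t(t-3)}{(1+2t)^2},\qquad Y=\frac{t^3}{(1+2t)^7}.
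\end{equation}

\begin{lemma}\label{one-node}
Let $t$ be transcendental over a prime field of any characteristic. Then $\v x=(1,1,1,1)$ is the only singular point of \eqref{pencil} in the torus. The Hessian determinant
at this point is $8t-3$.
\end{lemma}

\begin{proof}
A point $\v x$ is singular if and only if the vector $(z_l\v x^{\v v_l})_l$ is a linear relation between the $\v v_l$ whose entries have sum $1$. Such a vector has the form
\eqref{horn} for some $t'$, and $t'$ gives the same $X,Y$ as $t$. Now
\[
\frac{dY}Y=(3-t)\frac{dX}X=\frac{(3-8t)\,dt}{t(1+2t)}\ne0,
\]
so $t$ is a rational function of $X$ and $Y$. Hence $t'=t$ and $\v x=(1,1,1,1)$. The Hessian matrix of \eqref{pencil} there is $(1+2t)\sum z_l\v v_l\v v_l^T$, and its determinant is $8t-3$.
\end{proof}

Let $Z$ be the closure of $f=0$ in a smooth projective toric scheme over $\Z$ whose fan refines the normal fan of $\Delta$. The proper faces of $\Delta$ are unimodular simplices. So, when
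$XY\ne0$, the variety $Z$ is smooth along the toric boundary, and its boundary strata are products of tori and complements of hyperplane arrangements. The residue $\Omega$ of
$f^{-1}d\v x/\v x$ is a regular $3$-form. For smooth $Z$ over $\C$, Batyrev's description of the Hodge filtration \cite{Ba93} gives $h^{3,0}=1$ and $h^{2,1}=\#(\Delta\cap\Z^4)-5=2$. It also shows that
$F^2H^3$ is spanned by $\Omega$ and its first derivatives in $X$ and $Y$.

On the curve \eqref{horn} we let $\tilde Z_t$ be the blow-up of the node. It is smooth and projective for general $t$, and $\Omega$ is regular on it. By the Picard--Fuchs operator $L\in\Q(t)[\theta]$ of the
pencil we mean the monic operator of least order which annihilates the class of $\Omega$ in $H^3(\tilde Z_t)$.

Put
\[
\Phi=\sum_{k,b\ge0}\frac{(1+7\eps)_{2k+7b}}{k!\,(1+3\eps)_{k+3b}\,(1+\eps)_b^4}\,X^kY^{b+\eps}=y_0+3\eps y_1+9\eps^2y_2+\cdots.
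\]
These series converge for small $X,Y$. On the curve \eqref{horn} they have the shape of the first three members of a standard basis. We use them to define $q$ and $V$.

Any two of $\v v_1,\ldots,\v v_5$ span an edge of $\Delta$. The corresponding $\Phi_\tau$ are sums over the vectors $(b,b,b,b,k+3b,k)$ with $k,b\ge0$. They are restrictions of one series in
$\eps_1,\ldots,\eps_5$, whose value at $(\eps,\eps,\eps,\eps,3\eps)$ is $\Phi$. Hence
\begin{equation}\label{qV}
q^3=q_1q_2q_3q_4q_5^3,\qquad 9V\in\sum_{i\le j\le5}\Z\,V_{ij}.
\end{equation}
For $i\le5$ Theorem \ref{toric} gives $q_i/z_i\in\Z\lb X,Y\rb$. So on the curve we have $q^3=t^3U(t)$ with $U\in1+t\Z\lb t\rb$.

\begin{proof}[Proof of Theorem \ref{nodal}(i)]
With $S=2\theta_X+7\theta_Y$ consider
\[
L_1=\theta_X(\theta_X+3\theta_Y)-X(S+1)(S+2),\qquad
L_2=\theta_Y^2(\theta_Y-2\theta_X)+4X\theta_Y^2(S+1)-7Y\partial_X^3.
\]
Let $C_{k,\beta}$ be the coefficient of $X^kY^\beta$ in $\Phi$, where $\beta=b+\eps$, and write $S$ also for $2k+7\beta$. Then
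\[
C_{k-1,\beta}=\frac{k(k+3\beta)}{S(S-1)}C_{k,\beta},\qquad(k+1)_3\,C_{k+3,\beta-1}=\frac{\beta^4}{S}C_{k,\beta}\quad(b\ge1).
\]
Since $(\beta-2k)S+4k(k+3\beta)=7\beta^2$, we get $L_1\Phi=0$, and in $L_2\Phi$ only the terms with $b=0$ remain. Their coefficients are $7\eps^4C_{k,\eps}/S=O(\eps^3)$. Thus $y_0,y_1,y_2$ are
annihilated by $L_1$ and $L_2$. The symbols of these operators have no common zero for general $X,Y$, so the system has rank at most $6$.

We show that all its solutions are periods of $\Omega$. By Deligne \cite{De87} the variation $H^3(Z,\C)$ is a direct sum of complex variations with irreducible monodromy. Since $h^{3,0}=1$, the form $\Omega$ lies in
one summand $H'$. Let $\delta$ be the vanishing cycle at a general point of the curve \eqref{horn}. The period $\int_\delta\Omega$ is a unit times the critical value of $f$, so it is not identically zero. By the
Picard--Lefschetz formula the Poincar\'e dual of $\delta$ lies in $H'$. It is real, so $H'=\overline{H'}$. As $H'$ contains $F^2$, we conclude that $H'=H^3(Z,\C)$. Hence the periods of $\Omega$ form an irreducible local
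system of rank $6$. One of them is $y_0$, the integral of $f^{-1}d\v x/\v x$ over a compact torus. Therefore $L_1,L_2$ annihilate all periods, and the periods exhaust the solutions.

The functions $y_0,y_1,y_2$ are locally holomorphic across the curve \eqref{horn} for small $t\ne0$. So they are periods over cycles orthogonal to $\delta$. These can be moved away from the node, and give periods of
$\tilde Z_t$. Now $H_3(\tilde Z_t,\C)\cong\delta^\perp/\delta$ is symplectic of rank $4$. Its monodromy at $t=0$ has a unipotent Jordan block of size at least $3$, hence of size $4$. By semisimplicity this local system is irreducible. So
$L$ is irreducible of order $4$, and it has a fourth solution
\[
y_3=y_0\Big(\frac16\log^3q+V\log q+V_3\Big),
\]
where $V_3$ is meromorphic at $0$ with constant term $0$.

The monodromy invariant bivectors are spanned by $y_0\wedge y_3-y_1\wedge y_2$ and $y_0\wedge y_1$. So the relation $\langle\Omega,\theta\Omega\rangle=0$, given by Griffiths transversality, says that
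$2V+\theta_qV_3$ is constant. Its constant term is $0$. Hence $V_3$ is holomorphic, and $L$ is of MUM-type and self-dual. Up to a factor on the left it equals $\theta_q^2K^{-1}\theta_q^2\,y_0^{-1}$.
\end{proof}

\section{Primes different from $3$}\label{sec:good}
Let $p\ne3$, so that $q\in t+t^2\Z_p\lb t\rb$. We apply Proposition \ref{second-order} with $I=\{1,\ldots,5\}$. For $\Sigma$ we take the fan of $\mathbb P(1,1,1,1,3)$ with rays
$\v v_1,\ldots,\v v_5$, and we take $w_1=\cdots=w_5=3$. Then $w$ is integral and $w_6=4$. Let $R_0$ be the ring of Witt vectors of $\overline{\mathbb F}_p$ and define $t\in R$ by $q(t)=s^7$.

Denote the coordinates in \eqref{pencil} by $\tilde{\v x}$ and substitute $\tilde x_l=\gamma_lx_l$. This multiplies both $z_i$ and $q_i$ by $\gamma^{\v v_i}$. There is a unique choice of $\gamma$ for which
$q_1=q_2=q_3=q_5=s^3$. By \eqref{qV} also $q_4=s^3$. Here $\gamma_1,\gamma_2,\gamma_3\in s^3R^\times$ and $\gamma_4\in s^4R^\times$. The new $z_l$ satisfy the conditions of Section \ref{sec:cartier}, and
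$q_i^\sigma=q_i^p$ for $i\in I$. The missing period comes from the node.

\begin{lemma}\label{residue}
In this situation a complementary period exists.
\end{lemma}

\begin{proof}
Let $O=R\lb\tilde x_1-1,\ldots,\tilde x_4-1\rb$. The linear function with coefficients $(3,3,3,4)$ agrees with $w$ on a maximal cone, so it is $\le w$. Hence admissible polynomials lie in $O$, and the numerator of $\eta_6$ is a unit.

The Hessian $8t-3$ is a unit and $R$ is strictly henselian, so the quadratic part of $f$ is split. The higher terms can be removed degree by degree. Thus $O=R\lb u_1,\ldots,u_4\rb$ with
$f=u_1u_2+u_3u_4$. We identify $\eta\in O[1/f]$ with the form $\eta\,d\v x/\v x$ and define $\rho:O[1/f]\to R[1/p]$ term by term:
\[
\rho\Big(m!\frac{u^\alpha\,du}{f^{m+1}}\Big)=
\begin{cases}a!\,b!&\text{if }\alpha=(a,a,b,b)\text{ and }a+b=m-1,\\0&\text{otherwise.}\end{cases}
\]
Up to a constant this is the integral over the local $4$-cycle at the node. The identity $(a+1)!\,b!+a!\,(b+1)!=(m+1)\,a!\,b!$ shows that $\rho$ is well defined. The identity
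$(a+1)\,a!\,b!=(a+1)!\,b!$ shows that it vanishes on exact forms. We have $\rho(\omega)=0$, and $\rho(\eta_6)$ is a unit.

For $A\in O$ and $m\ge1$ the value $\rho(m!A/f^{m+1})$ lies in $\lfloor(m-1)/2\rfloor!\,R$. So $\rho$ extends, with values in $R$, to sums $\sum_mm!A_m/f^{m+1}$, and in particular to $\sM$. The result does not depend on the representation, because
the $m$-th partial sum of a vanishing series has the form $m!A/f^{m+1}$. Applying $\sigma$ to all coefficients gives $\rho^\sigma$.

It remains to compare $\rho$ with $\rho'=\rho^\sigma\circ\cartier$. The substitution $\v x\mapsto\v x^p$ becomes the map $\tilde x_l\mapsto(\gamma_l^\sigma/\gamma_l^p)\,\tilde x_l^p$ of $O$, where
$\gamma_l^\sigma/\gamma_l^p\in1+pR$. The ring $O$ is free over the image of this map, with a basis of monomials in $\tilde{\v x}$, and $\cartier$ takes the coefficient of $1$. So $\cartier$ is defined on $O$ and is continuous for the
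$(p,u_1,\ldots,u_4)$-adic topology. Formula \eqref{expansion} remains valid for $A\in O$. It shows that $\rho'$ commutes with infinite sums as above, and that $\rho'(A/f^{m+1})$ is continuous in $A$ for fixed $m$. Since
$\cartier\circ x_l\partial_{x_l}=p\,x_l\partial_{x_l}\circ\cartier$, the map $\rho'$ also vanishes on exact forms.

Each $u_l$ is a partial derivative of $f$. So, modulo exact forms and after inverting $p$, integration by parts reduces $u^\alpha du/f^{m+1}$ to a multiple of a similar form with $\alpha=0$ or $m=0$. With the exception of $du/f^2$ these are
homogeneous of non-zero degree, hence exact by Euler's formula. It follows that $\rho'$ is a constant multiple of $\rho$.
\end{proof}

By Proposition \ref{second-order} and \eqref{qV} we now have
\begin{equation}\label{two}
2\big(V(q)-p^{-2}V(q^p)\big)\in\Z_p\lb q\rb,\qquad\text{hence}\qquad 2A_r/r^2\in\Z_p\qquad(p\ne3).
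\end{equation}
Write $K=1+\sum k_rq^r$. We have $A_1=-4/3$ and $A_2=-400/9$ by \eqref{first-terms} below. Since $k_{p^e}=A_1+A_p+\cdots+A_{p^e}$, it follows from \eqref{two} that
\begin{equation}\label{units}
\ord_p(k_{p^e})=\ord_p(4)\qquad\text{for all }e\ge0 .
\end{equation}
The third power of $r$ comes from Poincar\'e duality, as in \cite{KSV06}. We need good reduction only at the generic point.

\begin{proof}[Proof of Theorem \ref{nodal}(ii)]
Let $\sO$ be the $p$-adic completion of $\Z_p\lb q\rb[1/q]$, with $q^\sigma=q^p$. In this proof $\theta$ stands for $\theta_q$. By Lemma \ref{one-node}, $\tilde Z_t$ is smooth and projective over $\sO$. Let $H$ be its third de Rham
cohomology modulo torsion. Crystalline cohomology provides a $\sigma$-linear map $\varphi:H\to H$ with
\[
\theta\varphi=p\varphi\theta,\qquad\langle\varphi a,\varphi b\rangle=p^3\langle a,b\rangle^\sigma,
\]
and for $p\ge5$ one has $\varphi(\Omega)\in p^3H$, see \cite{Ka73}, \cite{Ma73}.

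A basis of $H[1/p]$ is given by $e_0=\Omega/y_0$, $e_1=\theta e_0$, $e_2=K^{-1}\theta e_1$, $e_3=\theta e_2$, and $\theta e_3=0$. By transversality $\langle e_0,e_1\rangle=\langle e_0,e_2\rangle=0$. Differentiation shows that
$\langle e_1,e_3\rangle=\langle e_2,e_3\rangle=0$ and that $\kappa=\langle e_0,e_3\rangle$ is constant. So $\kappa$ is a non-zero rational number which does not depend on $p$.

We solve $\theta\varphi=p\varphi\theta$ successively, using that a derivative $\theta h$ has constant term $0$. The result is
\begin{align*}
\varphi e_3&=\gamma e_3,&\varphi e_1&=p^2\gamma\,(e_1+g_1e_2+g_2e_3),\\
\varphi e_2&=p\gamma\,(e_2+\alpha e_3),&\varphi e_0&=p^3\gamma\,(e_0+\alpha e_1+h_2e_2+h_3e_3),
\end{align*}
where $\gamma,\alpha\in\Q_p$ and where $g_1,g_2,h_2,h_3\in\sO[1/p]$ satisfy
\[
\theta g_1=K^\sigma-K,\qquad\theta g_2=\alpha K^\sigma-g_1,\qquad\theta h_2=g_1-\alpha K,\qquad\theta h_3=g_2-h_2 .
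\]
The pairing of $\varphi e_0$ with $\varphi e_3$ shows that $\gamma=\pm1$. By \eqref{two} the series $\alpha\theta K=K^\sigma-K-\theta^2h_2$ lies in $\theta^2\sO[1/p]$. So the numbers $\alpha k_r/r$ are $p$-adically bounded, and \eqref{units} forces $\alpha=0$.

It follows that $\theta^3h_3=2(K-K^\sigma)$. With $G=\sum(A_r/r^3)\Li_3(q^r)$ this says that $h_3$ and $2(G-p^{-3}G^\sigma)$ differ by a constant. By Lemma \ref{moebius} the numbers $A_r/r^3$ are $p$-adically bounded.
If $p\ge5$, then $\kappa h_3=\pm p^{-3}\langle e_0,\varphi e_0\rangle\in\sO$. So they are $p$-integral as soon as $p\ge5$ and $\kappa$ is a $p$-adic unit.
\end{proof}

\section{Denominators at $3$}\label{sec:three}
We need the first terms of $\Phi$. Omitting $XY$, $X^4$, $Y^2$ and their multiples, we have
\[
\log q^3=\log Y+15X+\frac{61}2X^2+82X^3+7266\,Y,\qquad
9V=4X+9X^2+\frac{220}9X^3+\frac{21413}3Y.
\]
On the curve $X=-3t+13t^2-40t^3+\cdots$ and $Y=t^3(1-14t+\cdots)$. Hence
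\begin{equation}\label{first-terms}
U=1-59t+\cdots,\qquad 9V=\sum_{m\ge1}c_mt^m=-12t+133t^2+\frac{16847}3t^3+\cdots.
\end{equation}

\begin{lemma}\label{growth}
We have $\ord_3(c_m)\ge-2\log_3m$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{toric} to $\Delta$, and give $z^\beta$ the degree $\beta_5$. All monomials in all $\Phi_\tau$ have degree $\ge0$. By \eqref{qV} we have $9V=\sum n_\beta\Li_2(q^\beta)$ with $n_\beta\in\Z$.
As $V$ has no terms of degree $0$, only $\beta$ with $\beta_5\ge1$ occur. Since the $q_i/z_i$ are integral, a monomial of degree $m$ has a coefficient of order at least $-2\log_3m$ in $9V$. Finally, $X^kY^b$ has degree $k+3b$ and lies in
$t^{k+3b}\Z\lb t\rb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nodal}(iii)]
We work over $\C_3$ and put $\varrho=3^{-3/2}$. The binomial series $(1+x)^{1/3}$ has radius of convergence $\varrho$, and $|(1+x)^{1/3}-1|\le3^{-1/2}$ for $|x|<\varrho$. Since $3\nmid59$, the map $t\mapsto U(t)-1$ is an isometric
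automorphism of the open unit disc. Therefore $q(t)=tU(t)^{1/3}$ has radius of convergence exactly $\varrho$. It satisfies $|q/t-1|\le3^{-1/2}$ on the disc $|t|<\varrho$, so it is an automorphism of this disc.

Put $W=-\frac34V=\sum(c_m/c_1)t^m$. By Lemma \ref{growth} this series converges for $|t|<1$. Moreover
\[
\ord_3(c_m/c_1)+\tfrac32(m-1)\ge\tfrac12\qquad(m\ge2).
\]
For $m=2,3$ this follows from \eqref{first-terms}, and for $m\ge4$ from Lemma \ref{growth}. So $|W/t-1|\le3^{-1/2}$ for $|t|\le\varrho$. Consequently $W$, as a series in $q$, converges for $|q|<\varrho$ and satisfies
$|W/q-1|\le3^{-1/2}$ there.

Suppose that the series in $q$ converged on a larger disc. The Gauss norm is a continuous function of the radius. So for some $\varrho'>\varrho$ both $t\mapsto W$ and $q\mapsto W$ would be automorphisms of the open disc of radius $\varrho'$.
Then $q(t)$ would converge on this disc, which is a contradiction.

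Thus $V(q)$ and $K(q)$ have radius of convergence $\varrho$, that is, $\limsup|k_r|^{1/r}=3^{3/2}$. In $A_r=\sum_{d\mid r}\mu(r/d)k_d$ the terms with $d<r$ are bounded by $3^{3r/4+o(r)}$. Hence $\limsup|A_r|^{1/r}=3^{3/2}$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nodal}(iv)]
Suppose that the numbers $A_r/r^2$ attached to $K(\lambda q)$ have bounded denominators. Choose a prime $p\ge5$ at which $\lambda$ is a unit. Taking $r=p^e$ we get
\[
\lambda^{p^e}k_{p^e}-\lambda^{p^{e-1}}k_{p^{e-1}}=O(p^{2e})\qquad(e\to\infty).
\]
By \eqref{two} the same holds with $1$ in place of $\lambda$, and by \eqref{units} the $k_{p^e}$ are units. Hence $\lambda^{(p-1)p^{e-1}}=1+O(p^{2e})$, which forces $\lambda^{p-1}=1$. So $\lambda=\pm1$. But then $K(\lambda q)$ still has $3$-adic radius of convergence $\varrho<1$, so its denominators are unbounded.
\end{proof}

\begin{thebibliography}{xx}
\bibitem{AESZ10} G. Almkvist, C. van Enckevort, D. van Straten, W. Zudilin, \emph{Tables of Calabi--Yau equations}, arXiv:math/0507430.
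\bibitem{BLP26} S. Bai, J. H. Lee, D. Pomerleano, \emph{Arithmetic geometry of quantum connections on Calabi--Yau $3$-folds}, arXiv:2601.01654.
\bibitem{Ba93} V. Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. 69 (1993), 349--409.
\bibitem{BB96} V. Batyrev, L. Borisov, \emph{On Calabi--Yau complete intersections in toric varieties}, in: Higher-dimensional complex varieties (Trento, 1994), de Gruyter, 1996, 39--65.
\bibitem{DCIII} F. Beukers, M. Vlasenko, \emph{Dwork crystals III: from excellent Frobenius lifts towards supercongruences}, arXiv:2105.14841.
\bibitem{BV} F. Beukers, M. Vlasenko, \emph{On $p$-integrality of instanton numbers}, Pure Appl. Math. Q. 19 (2023), 7--44; arXiv:2109.10427.
\bibitem{BVzeta} F. Beukers, M. Vlasenko, \emph{Frobenius structure and $p$-adic zeta values}, arXiv:2302.09603.
\bibitem{BS24} S. Bleau, N. Sheridan, \emph{On the positivity and integrality of coefficients of mirror maps}, arXiv:2409.07601.
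\bibitem{COGP91} P. Candelas, X. de la Ossa, P. Green, L. Parkes, \emph{A pair of Calabi--Yau manifolds as an exactly soluble superconformal theory}, Nuclear Phys. B 359 (1991), 21--74.
\bibitem{De11} E. Delaygue, \emph{Criterion for the integrality of the Taylor coefficients of mirror maps in several variables}, arXiv:1108.4352.
\bibitem{De87} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.
\bibitem{GHHPS} S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, N. Sheridan, \emph{Integrality of mirror maps and arithmetic homological mirror symmetry for Greene--Plesser mirrors}, arXiv:2312.01949.
\bibitem{Giv98} A. Givental, \emph{A mirror theorem for toric complete intersections}, in: Topological field theory, primitive forms and related topics, Progr. Math. 160, Birkh\"auser, 1998, 141--175.
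\bibitem{HLY96} S. Hosono, B. H. Lian, S.-T. Yau, \emph{GKZ-generalized hypergeometric systems in mirror symmetry of Calabi--Yau hypersurfaces}, Comm. Math. Phys. 182 (1996), 535--577.
\bibitem{IP18} E. N. Ionel, T. H. Parker, \emph{The Gopakumar--Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018), 1--64.
\bibitem{Kap91} M. Kapranov, \emph{A characterization of $A$-discriminantal hypersurfaces in terms of the logarithmic Gauss map}, Math. Ann. 290 (1991), 277--285.
\bibitem{Ka73} N. Katz, \emph{Travaux de Dwork}, S\'eminaire Bourbaki 409, Lecture Notes in Math. 317, Springer, 1973, 167--200.
\bibitem{KP08} A. Klemm, R. Pandharipande, \emph{Enumerative geometry of Calabi--Yau 4-folds}, Comm. Math. Phys. 281 (2008), 621--653.
\bibitem{Ko68} E. Kolchin, \emph{Algebraic groups and algebraic dependence}, Amer. J. Math. 90 (1968), 1151--1164.
\bibitem{KSV06} M. Kontsevich, A. Schwarz, V. Vologodsky, \emph{Integrality of instanton numbers and $p$-adic B-model}, Phys. Lett. B 637 (2006), 97--101.
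\bibitem{KR08} C. Krattenthaler, T. Rivoal, \emph{Multivariate $p$-adic formal congruences and integrality of Taylor coefficients of mirror maps}, arXiv:0804.3049.
\bibitem{Ma73} B. Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. 98 (1973), 58--95.
\bibitem{DS18} D. van Straten, \emph{Calabi--Yau operators}, arXiv:1704.00164.
\bibitem{Vol07} V. Vologodsky, \emph{On the $N$-integrality of instanton numbers}, arXiv:0707.4617.
\end{thebibliography}
\end{document}
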